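\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{HYP}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vs}{\mathbf{s}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vk}{\boldsymbol{\kappa}}
\newcommand{\vl}{\boldsymbol{\lambda}}
\DeclareMathOperator{\wt}{wt}
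\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gowers Norms of Power Maps over Finite Fields]
{Gowers Norms of Power Maps and Zeros of Power Sums over Finite Fields:\\
The Case of Arbitrary Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F_q$ be a finite field of characteristic $p$ with a nontrivial additive character $\psi$. Let $m$ be any exponent prime to $q-1$. We determine the Gowers $U^k$-norm of $\psi(x^m)$ up to polynomial equivalence, with constants depending only on $k$. The norm is large exactly when $x^m$ agrees, on a subgroup of small index, with a monomial whose exponent has base $p$ digit sum less than $k$. We deduce this from a structure theorem for the zeros of sums of products of arbitrarily high powers of polynomials of bounded degree.

\medskip
\noindent\textit{R\'esum\'e.}
Soient $\F_q$ un corps fini de caract\'eristique $p$, $\psi$ un caract\`ere additif non trivial et $m$ un exposant premier \`a $q-1$. Nous d\'eterminons la norme de Gowers $U^k$ de $\psi(x^m)$ \`a \'equivalence polynomiale pr\`es, avec des constantes ne d\'ependant que de $k$. La preuve repose sur un th\'eor\`eme de structure pour les z\'eros des sommes de produits de puissances arbitraires de polyn\^omes de degr\'e born\'e.
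\end{abstract}


\maketitle

\section{Introduction}\label{sec1}

\subsection{Motivation of this work}\label{sec1.1}

Let $q=p^n$ and let $\psi$ be a nontrivial additive character of $\F_q$. For a map $F\colon\F_q\to\F_q$ put
\[
\Delta^kF(x,h_1,\dots,h_k):=\sum_{S\subseteq\{1,\dots,k\}}(-1)^{k-|S|}F(x+h_S),\qquad h_S:=\sum_{j\in S}h_j .
\]
The Gowers norm \cite{Gowers} of the phase $\psi(F)$ is given by $\|\psi(F)\|_{U^k}^{2^k}=\Ex\,\psi(\Delta^kF)$, where $\Ex$ is the mean over all the variables. It bounds the correlation of $\psi(F)$ with every polynomial phase of degree less than $k$ on the $\F_p$-vector space $\F_q$ (see \cite[Chapter 11]{TaoVu}). For $p=2$ it therefore gives lower bounds for the distance from $\Tr F$ to the Reed--Muller codes, which cryptographers call the higher order nonlinearity.

The power maps $F(x)=x^m$ are among the most studied examples, in the theory of exponential sums \cite{Bourgain}, in cryptography \cite{Carlet} and in complexity theory \cite{Kopparty}. The basic problem is to decide \emph{for which exponents $m$ the norm $\|\psi(x^m)\|_{U^k}$ is small}. For $m$ prime to $q-1$ this amounts to counting the zeros of the polynomial $\Delta^kx^m$. If $m\le q^{1-\varepsilon}$, a bound by the degree suffices. For a typical exponent, however, neither $m$ nor any of its Frobenius twists is that small. The inverse theory of the Gowers norms (see \cite{TaoZiegler}, and \cite{Milicevic} for recent quantitative results) converts a large norm into a correlation, but it does not say for which $m$ this happens. To our knowledge the problem has been open for every $k\ge3$, even over prime fields.

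In this paper we solve it for all $k$ and all finite fields (Theorem \ref{main}). We first recall what was known.

\subsection{Bourgain's work \cite{Bourgain}}\label{sec1.2}

Using the sum-product phenomenon, Bourgain proved the following. For all $T\ge1$ and $\varepsilon>0$ there is $\delta>0$ such that, if $p$ is a sufficiently large prime and the exponents $1\le m_1,\dots,m_T<p-1$ satisfy
\[
\gcd(m_i,p-1)<p^{1-\varepsilon},\qquad \gcd(m_i-m_j,p-1)<p^{1-\varepsilon}\quad(i\ne j),\tag{1.2.1}
\]
then
\[
\Big|\sum_{x\in\F_p^\times}\psi(b_1x^{m_1}+\dots+b_Tx^{m_T})\Big|\le p^{1-\delta}\quad\text{for all }(b_1,\dots,b_T)\in\F_p^T\setminus\{0\}.\tag{1.2.2}
\]
Taking the exponents $m$ and $1$ answers our question for $k=2$ over prime fields. Sum-product methods also apply to exponential sums over other finite fields, see \cite{BourgainChang}.

\subsection{Carlet's work \cite{Carlet} and Kopparty's work \cite{Kopparty}}\label{sec1.3}

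For $k\ge3$ the known results concern special exponents. Carlet bounded the nonlinearity of every order of the inverse function $x^{q-2}$ in characteristic $2$, by repeated differencing, and also treated the Welch exponent. Kopparty proved that root extraction and power residuosity in $\F_{2^n}$ cannot be approximated by polynomials of low degree. For these functions he allows the degree to be a small power of $n$, which is far beyond the range considered here. Kaufman and Lovett \cite{KaufmanLovett} extended the Weil bound to the sum of a polynomial of degree at most $q^{1/2-\varepsilon}$ and a sparse polynomial whose exponents have small digit sums. Over prime fields, Fouvry, Kowalski and Michel \cite{FKM} proved an inverse theorem for all the Gowers norms of trace functions of bounded conductor. This covers bounded $m$.

\subsection{Our work in this paper}\label{sec1.4}

Write $\wt(t)$ for the sum of the base $p$ digits of an integer $t\ge0$, and define
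\[
\gamma_k(m):=\min\Big\{\frac{q-1}{\gcd(m-t,\,q-1)}\ \Big|\ t\ge0,\ \wt(t)<k\Big\}.
\]
This is the least index of a subgroup of $\F_q^\times$ on which $x^m$ agrees with a monomial of weight less than $k$. Our main result (Theorem \ref{main}) says that such a subgroup is the only obstruction to uniformity: for $k\ge2$ and $m$ prime to $q-1$,
\[
\frac1{3\gamma_k(m)}\ \le\ \|\psi(x^m)\|_{U^k}\ \le\ \frac{C}{\gamma_k(m)^{1/C}},
\]
where $C$ depends only on $k$. For other exponents, and for sparse polynomials, the upper bound has an additional term which is an ordinary exponential sum. In particular (1.2.2) extends to all the Gowers norms (Corollary \ref{corprime}). Our constants are effective, but we have not tried to make them small.

The proof goes through a general theorem on equations
\[
\sum_{i=1}^Tc_i\,f_1^{m_{i1}}\cdots f_\rho^{m_{i\rho}}=0,
\]
where $T$ and the degree of $f_1\cdots f_\rho$ are bounded and the exponents are arbitrary. We show that the solution set is a union of power residue classes, apart from a set that is smaller than the whole space by a power of $q$ (Theorem \ref{zeros}). For sparse polynomials in one variable, that is for $\rho=1$ and $f_1=x$, results of this kind are due to Canetti et al.\ \cite{CFKLLS}, Bi, Cheng and Rojas \cite{BCR} and Kelley \cite{Kelley}. Their proofs lower the degree by a substitution $x\mapsto x^e$, which is not available for several $f_j$. Theorem \ref{zeros} also gives an inverse theorem with polynomial bounds for all maps of the above shape (Theorem \ref{inverse}).

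We use Stepanov's method \cite{Stepanov}, in the spirit of its applications to multiplicative subgroups by Heath-Brown and Konyagin \cite{HBK} and, in arbitrary finite fields, by Cochrane, Cochrane and Spencer \cite{CCS}. The difficulty is to show that the auxiliary function is not zero, since Frobenius creates many identities among high powers. We control these identities by the orders of St\"ohr and Voloch \cite{SV} and by a Wronskian argument familiar from $abc$ theorems in characteristic $p$ (cf.\ \cite{Wang}). It is known from the work of Moosa and Scanlon \cite{MS} and of Derksen and Masser \cite{DM} that the solutions of a unit equation are built from Frobenius twists. We need a version in which the number of twists is bounded in terms of the rank of the group, whatever the number of terms, and all other bounds are polynomial and independent of $p$. This is Proposition \ref{relations}.

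\section{Kummer Covers}\label{sec2}

In this section we introduce the curves that will carry the auxiliary function. Let $\F$ be an algebraic closure of $\F_q$. We write $\|\cdot\|$ for the maximum norm of an integer vector and use multi-index notation for products.

Let $f_1,\dots,f_\rho\in\F[x]$ be nonconstant polynomials whose product $f$ is squarefree of degree at most $d$. Thus $\rho\le d$. For $N\ge1$ prime to $p$, let $Y$ be the affine curve
\[
z_j^N=f_j(x)\quad(1\le j\le\rho),\qquad f(x)\neq0 .
\]
By Kummer theory $Y$ is irreducible and \'etale of degree $N^\rho$ over the $x$-line with the roots of $f$ removed. Moreover, functions $\vz^{\va}$ whose exponents are distinct modulo $N$ are linearly independent over $\F(x)$. Let $K$ be the function field of $Y$.

Fix $x_0\in\F$ with $f(x_0)\ne0$ and put $\xi:=x-x_0$. A \emph{monomial} is a function $\xi^{a_0}\vz^{\va}$ with $a_0\in\Z$ and $\va\in\Z^\rho$, and we call $\va$ its \emph{exponent}. Let $v_j$ be the normalized valuation of $K$ at a place above a root of $f_j$. This place has ramification index $N$, so that
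\[
v_j(\xi^{a_0}\vz^{\va})=a_j,\qquad 0\le v_j(\varphi)\le N\deg\varphi\quad(0\ne\varphi\in\F[x]).\tag{2.0.1}
\]

\begin{lemma}\label{degree}
A nonzero $\F$-linear combination of monomials $\xi^{a_0}\vz^{\va}$ with $0\le a_0\le L$ and $\|\va\|\le L$ has at most $3dN^dL$ zeros on $Y$, counted with multiplicity.
\end{lemma}

\begin{proof}
On the smooth completion of $Y$ its polar divisor is at most $L$ times the divisor $(\xi)_\infty+\sum_j\big((z_j)_0+(z_j)_\infty\big)$. The latter has degree $N^\rho+2N^{\rho-1}\deg f\le3dN^d$.
\end{proof}

Since $K/\F(x)$ is separable, there is a unique homomorphism of $\F$-algebras
\[
\Theta_\tau\colon K\longrightarrow K[[\tau]],\qquad \Theta_\tau(u)=\sum_{e\ge0}D^{(e)}u\cdot\tau^e,
\]
with $D^{(0)}u=u$ and $\Theta_\tau(x)=x+\tau$. The $D^{(e)}$ are the Hasse derivatives. At every point $Q$ of $Y$ the function $x-x(Q)$ is a uniformizer. Hence a regular function $u$ on $Y$ vanishes to order at least $M$ at $Q$ if and only if $D^{(e)}u(Q)=0$ for all $e<M$.

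\begin{lemma}\label{hasse}
\begin{enumerate}
\item[i)] The function $f^eD^{(e)}(\vz^{\va})/\vz^{\va}$ is a polynomial in $x$ of degree at most $de$. So is $(\xi f)^eD^{(e)}(u)/u$ for every monomial $u$.
\item[ii)] Let $P$ be a power of $p$. Then $D^{(e)}$ is $K^P$-linear for $e<P$. Elements of $K$ are linearly independent over $K^P$ if and only if their images under $\Theta_\tau$ are linearly independent over $K$ modulo $\tau^P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\frac{\Theta_\tau(\xi^{a_0}\vz^{\va})}{\xi^{a_0}\vz^{\va}}=\Big(1+\frac\tau\xi\Big)^{a_0}\prod_j\prod_{f_j(\alpha)=0}\Big(1+\frac\tau{x-\alpha}\Big)^{a_j/N},
\]
where $a_j/N\in\Z_p$. The coefficient of $\tau^e$ is a form of degree $e$ in $1/\xi$ and the $1/(x-\alpha)$, and $1/\xi$ does not occur if $a_0=0$. This gives i).

Since $\Theta_\tau(u^P)\equiv u^P\pmod{\tau^P}$, the first claim in ii) holds, and $a\otimes u\mapsto a\Theta_\tau(u)$ defines a $K$-algebra map $K\otimes_{K^P}K\to K[\tau]/(\tau^P)$. Its image contains $\tau$, and both sides have dimension $P$ over $K$. So it is an isomorphism, and the second claim follows.
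\end{proof}

\section{Power Sums}\label{sec3}

\subsection{Power sums and residue classes}\label{sec3.1}

Let $f_1,\dots,f_\rho\in\F_q[x_1,\dots,x_s]$ be nonconstant polynomials whose product $f$ is squarefree of total degree at most $d$. Put $X:=\{x\in\F_q^s\mid f(x)\ne0\}$. A \emph{power sum of type} $(d,T)$ is an expression
\[
E=\sum_{i=1}^Tc_i\vf^{\vm_i},\qquad c_i\in\F_q^\times,\quad\vm_i\in\Z^\rho .
\]
It defines a function on $X$. For a divisor $g$ of $q-1$ and a tuple $\zeta\in\mu_g^\rho$ of $g$-th roots of unity, we call
\[
X_\zeta:=\{x\in X\mid f_j(x)^{(q-1)/g}=\zeta_j\text{ for all }j\}
\]
a \emph{class of order} $g$. There are at most $g^d$ of these classes, and they partition $X$.

\subsection{Reductions}\label{sec3.2}

A \emph{reduction of order} $g$ of $E$ consists of an integer $l\ge0$, a partition of $\{1,\dots,T\}$ into \emph{blocks} $\cB$, an index $i(\cB)$ in each block, and vectors $\vt_i,\vk_i\in\Z^\rho$ such that
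\[
p^l(\vm_i-\vm_{i(\cB)})=\vt_i+\frac{q-1}g\,\vk_i\qquad(i\in\cB).\tag{3.2.1}
\]
Its \emph{size} is $\max_i\|\vt_i\|$. Note that this notion involves only $q$ and the exponents. For $\zeta\in\mu_g^\rho$ we define the \emph{block sums}
\[
E_{\cB,\zeta}:=\sum_{i\in\cB}c_i^{p^l}\zeta^{\vk_i}\vf^{\vt_i}\ \in\ \F_q(x_1,\dots,x_s).
\]
As functions on $X_\zeta$ we have $E^{p^l}=\sum_{\cB}\vf^{p^l\vm_{i(\cB)}}E_{\cB,\zeta}$. We say that $\zeta$ and its class are \emph{degenerate} if every block sum $E_{\cB,\zeta}$ is the zero rational function. In that case $E$ vanishes on the whole of $X_\zeta$. The zeros of $E$ in the other classes are called \emph{sporadic}.

\subsection{Differences}\label{sec3.3}

For a map $F\colon\F_q^s\to\F_q$, or a rational function in $s$ variables, define $\Delta^kF$ as in Section \ref{sec1.1}. For a map $F$, let $\theta_k(F)$ be the proportion of points of $(\F_q^s)^{k+1}$ at which $\Delta^kF$ vanishes. We say that $F$ has \emph{algebraic degree less than} $k$ if $\theta_k(F)=1$. Equivalently, in coordinates over $\F_p$ it is given by polynomials of degree less than $k$.

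\begin{lemma}\label{weight}
For $t\ge0$, the polynomial $\Delta^kx^t\in\F_p[x,h_1,\dots,h_k]$ is zero if and only if $\wt(t)<k$.
\end{lemma}

\begin{proof}
By inclusion and exclusion, $\Delta^kx^t$ consists of those terms of $(x+h_1+\dots+h_k)^t$ that involve every $h_j$. The multinomial coefficient attached to $t=t_0+\dots+t_k$ is nonzero modulo $p$ exactly when this addition has no carries in base $p$. Such a decomposition with $t_1,\dots,t_k>0$ exists if and only if $\wt(t)\ge k$.
\end{proof}

\section{Sparsity Properties}\label{sec4}

A vector $\va\in\Z^\rho$ is called \emph{$(w,R)$-sparse} if
\[
\va=p^{l_1}\ve_1+\dots+p^{l_w}\ve_w\quad\text{with }l_\nu\ge0,\ \ve_\nu\in\Z^\rho,\ \|\ve_\nu\|\le R .
\]
We first show that linear relations among monomials come only from sparse exponents. We then split the exponents of a power sum into a sparse part and a free part. The notation of Section \ref{sec2} remains in force.

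\subsection{Orders and linear relations}\label{sec4.1}

Let $V\subset K$ be a finite dimensional $\F$-subspace, and let $\widehat V\subset K[[\tau]]$ be the $K$-span of $\Theta_\tau(V)$. The \emph{orders} of $V$ are the $\tau$-adic valuations of the nonzero elements of $\widehat V$. There are at most $\dim V$ of them. The sum of an order of $V$ and an order of $V'$ is an order of the space $VV'$ spanned by the products. The next lemma is the $p$-adic criterion of \cite[Section 1]{SV}; we include a proof.

\begin{lemma}\label{padic}
If $e$ is an order of $V$ and $\binom e{e'}\not\equiv0\pmod p$, then $e'$ is an order of $V$.
\end{lemma}

\begin{proof}
Let $\Psi\colon K[[\tau]]\to K[[\sigma,\tau]]$ be the continuous homomorphism that acts on $K$ by $\Theta_\sigma$ and sends $\tau$ to $\tau-\sigma$. Both $\Psi\circ\Theta_\tau$ and $\Theta_\tau$ lift the identity of $K$ and send $x$ to $x+\tau$, so they are equal by separability. Let $\phi=\sum_ja_j\Theta_\tau(u_j)$, with $a_j\in K$ and $u_j\in V$, have leading term $a\tau^e$. Then $\Psi(\phi)=\sum_j\Theta_\sigma(a_j)\Theta_\tau(u_j)$, so the coefficient of each power of $\sigma$ in $\Psi(\phi)$ lies in $\widehat V$. The homogeneous part of lowest degree of $\Psi(\phi)$ is $a(\tau-\sigma)^e$. Hence the coefficient of $\sigma^{e-e'}$ has valuation $e'$.
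\end{proof}

For the rest of this subsection let $u_1,\dots,u_r$ be monomials and let $B>(4r+3)^r$ be an integer. Let $V$ be the span of the monomials $\vu^{\vb}$ with $\vb\in\Z^r$ and $\|\vb\|\le B$. Put $J:=(2B+1)^r$, so that $\dim V\le J$.

\begin{lemma}\label{windows}
There are powers $P_1<\dots<P_w$ of $p$, with $0\le w\le2r$, such that every positive order of $V$ lies in one of the intervals $[P_\nu,BJP_\nu)$.
\end{lemma}

\begin{proof}
Let $e>0$ be an order, and write $cP\le e<(c+1)P$ with $P$ a power of $p$ and $1\le c<p$. By Lemma \ref{padic} and Lucas' theorem, $0,P,\dots,cP$ are orders. Thus $P$ is an order, $c+1\le J$, and $e<JP$.

Let $P_1$ be the least power of $p$ that is an order, and let $P_{\nu+1}$ be the least such power with $P_{\nu+1}\ge BP_\nu$, as long as one exists. Every power of $p$ that is an order lies in some $[P_\nu,BP_\nu)$. So the intervals in the statement contain all positive orders.

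Suppose that this sequence has at least $w'=2r+1$ terms. By induction we have $\sum_{\mu\le\nu}(B-1)P_\mu<BP_\nu$, so the $B^{w'}$ sums $\sum_{\nu\le w'}b_\nu P_\nu$ with $0\le b_\nu<B$ are distinct. As $1\in V$, they are all orders of $V^{w'B}$. Hence
\[
B^{2r+1}\le\dim V^{w'B}\le(2w'B^2+1)^r\le(4r+3)^rB^{2r},
\]
contrary to the choice of $B$.
\end{proof}

A vanishing sum of nonzero terms is \emph{minimal} if no proper nonempty subsum vanishes. Every vanishing sum of nonzero terms can be partitioned into minimal ones.

\begin{proposition}\label{relations}
Let $\sum_\lambda c_\lambda y_\lambda=0$ be a minimal vanishing sum, where $c_\lambda\in\F^\times$ and each $y_\lambda$ is one of the monomials $\vu^{\vb}$ with $\|\vb\|\le B$ (repetitions are allowed). Then the exponent of every quotient $y_\lambda/y_{\lambda'}$ is $(2r,4dNBJ^3)$-sparse.
\end{proposition}

\begin{proof}
Let $\va$ be the exponent of such a quotient. Fix a power $P>1$ of $p$, and let $\epsilon(P)$ be the largest order of $V$ that is less than $P$. We claim that
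\[
\dist(a_j,P\Z)\le2dNJ^2\epsilon(P)\qquad(1\le j\le\rho).\tag{4.3.1}
\]
Choose among the $y_\lambda$ a basis $(y_\mu)_{\mu\in\Lambda}$ of their span over $K^P$. Then $|\Lambda|\le J$. For $\lambda\notin\Lambda$ write $y_\lambda=\sum_{\mu\in\Lambda}\eta_{\lambda\mu}y_\mu$ with $\eta_{\lambda\mu}\in K^P$, and join $\lambda$ to $\mu$ by an edge if $\eta_{\lambda\mu}\ne0$. The $K^P$-spans of the connected components of this bipartite graph form a direct sum. So the subsum over each component vanishes, and by minimality the graph is connected. Any two vertices are then joined by a path with at most $2J$ edges.

By Lemma \ref{hasse} ii), the series $\Theta_\tau(y_\mu)$ with $\mu\in\Lambda$ are linearly independent modulo $\tau^P$. Bringing them to echelon form, we find orders $e_1<\dots<e_{|\Lambda|}\le\epsilon(P)$ of $V$ for which the matrix $(D^{(e_i)}y_\mu)_{i,\mu}$ is invertible. By Lemma \ref{hasse} i), $\varphi_{i\lambda}:=(\xi f)^{e_i}D^{(e_i)}(y_\lambda)/y_\lambda$ is a polynomial of degree at most $de_i$. Applying $D^{(e_i)}$ to the expansion of $y_\lambda$ gives
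\[
\varphi_{i\lambda}=\sum_{\mu\in\Lambda}\frac{\eta_{\lambda\mu}y_\mu}{y_\lambda}\,\varphi_{i\mu}\qquad(1\le i\le|\Lambda|).
\]
If $\lambda$ and $\mu$ are joined, Cramer's rule shows that $\eta_{\lambda\mu}y_\mu/y_\lambda$ is a quotient of two nonzero polynomials of degree at most $dJ\epsilon(P)$. Since $v_j(\eta_{\lambda\mu})\in P\Z$, it follows from (2.0.1) that $v_j(y_\mu/y_\lambda)$ is within $dNJ\epsilon(P)$ of $P\Z$. Summing along a path proves (4.3.1).

Now take $P_1,\dots,P_w$ from Lemma \ref{windows}. If $w=0$, then $\epsilon(P)=0$ for all $P$, and so $\va=0$. Suppose that $w\ge1$ and put $R_0:=2dNBJ^3$. There is no positive order below $P_1$, so $\va\equiv0\pmod{P_1}$. For $1\le\nu<w$ we have $\epsilon(P_{\nu+1})<BJP_\nu$. Hence there is a vector $\va_\nu\equiv\va\pmod{P_{\nu+1}}$ with $\|\va_\nu\|\le R_0P_\nu$. Letting $P\to\infty$ in (4.3.1) gives $\|\va\|\le R_0P_w$. Put $\va_0:=0$ and $\va_w:=\va$. Then $\va_\nu-\va_{\nu-1}=P_\nu\ve_\nu$ with $\ve_\nu\in\Z^\rho$ and $\|\ve_\nu\|\le2R_0$, and $\va=\sum_\nu P_\nu\ve_\nu$.
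\end{proof}

\subsection{The sparse and free parts of the exponents}\label{sec4.2}

A family $(\vv_\nu)_{\nu\in I}$ in $\Z^\rho$ is called \emph{$(w,R)$-free} if no combination $\sum b_\nu\vv_\nu$, with integers $|b_\nu|\le R$ that are not all zero, is congruent modulo $q-1$ to a $(w,R)$-sparse vector. Since $p^n\equiv1\pmod{q-1}$, this property is unchanged if the family is multiplied by a power of $p$ and reduced modulo $q-1$.

Fix $d$, $T$ and an integer $H\ge2$. To positive integers $w$ and $R$ we attach the numbers
\[
A:=(HR)^{2d+2},\qquad w^*:=2(T+2)+Tw,\qquad R^*:=A^{12T+32}.
\]

\begin{lemma}\label{split}
There is a constant $C_1=C_1(d,T)$ with the following property. For any $\vm_1,\dots,\vm_T\in\Z^\rho$ there are positive integers $w\le C_1$ and $N\le R\le H^{C_1}$ with $p\nmid N$, an integer $l\ge0$, and congruences
\[
Np^l\vm_i\equiv\vn_i:=\vs_i+\sum_{\nu\in I}a_{i\nu}\vv_\nu\pmod{q-1}\qquad(1\le i\le T)\tag{4.4.1}
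\]
in which
\begin{enumerate}
\item[i)] the family $(\vv_\nu)_{\nu\in I}$ is $(w^*,R^*)$-free, $|I|\le T$ and $\|\vv_\nu\|\le q$;
\item[ii)] the $a_{i\nu}$ are integers with $|a_{i\nu}|\le R$;
\item[iii)] each $\vs_i$ is $(w,R)$-sparse and $\|\vs_i\|\le wRq^{1-1/(Tw)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We consider congruences $N\vm_i\equiv\vs_i+\sum_{\nu\in I}a_{i\nu}\vm_\nu$ with $I\subseteq\{1,\dots,T\}$, $1\le N\le R$, $|a_{i\nu}|\le R$ and $(w,R)$-sparse $\vs_i$. We start with the trivial ones, where $I=\{1,\dots,T\}$, $w=R=N=1$ and $\vs_i=0$. If $(\vm_\nu)_{\nu\in I}$ is not $(w^*,R^*)$-free, then $\sum b_\nu\vm_\nu\equiv\vs$ for a $(w^*,R^*)$-sparse $\vs$, with $|b_\nu|\le R^*$ and some $b_\mu>0$. Therefore
\[
b_\mu N\vm_i\equiv(b_\mu\vs_i+a_{i\mu}\vs)+\sum_{\nu\in I\setminus\{\mu\}}(b_\mu a_{i\nu}-a_{i\mu}b_\nu)\vm_\nu .
\]
These congruences have the same form, with $I\setminus\{\mu\}$, $w+w^*$ and $2RR^*$ in place of $I$, $w$ and $R$. The empty family is free, so the process stops after at most $T$ steps. At that point $w\le C_1$ and $R\le H^{C_1}$ for a suitable $C_1(d,T)$.

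The vectors $\vs_i$ involve at most $Tw$ powers of $p$, whose exponents matter only modulo $n$. On the cycle $\Z/n\Z$ these exponents leave a gap of length at least $n/(Tw)$. So there is $l'\ge0$ such that, after adding $l'$ and reducing modulo $n$, all of them lie in $[0,n-n/(Tw)]$. Multiply the congruences by $p^{l'}$, reduce the powers of $p$ in $p^{l'}\vs_i$ in this way, and let $\vv_\nu$ be the reduction of $p^{l'}\vm_\nu$ modulo $q-1$. Finally, write $Np^{l'}=N'p^l$ with $p\nmid N'$ and replace $N$ by $N'$.
\end{proof}

We keep the data of Lemma \ref{split}, and make the following assumption until the end of Section \ref{sec5.1}.

\begin{hypothesis}\label{hyp}
We have $C_2\le H\le q^{1/C_2}$ for a sufficiently large constant $C_2=C_2(d,T)$.
\end{hypothesis}

Since $w\le C_1$ and $A$ is at most a bounded power of $H$, this ensures that $A$ is as large as we wish in terms of $d$ and $T$, and that
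\[
A>3dR^d,\qquad A^5\le q,\qquad\|\vs_i\|\le q/A^5,\qquad\|\vn_i\|\le(T+1)Rq.\tag{4.5.1}
\]
Form the curve $Y$ with the integer $N$ of Lemma \ref{split}, and put $u_i:=\vz^{\vn_i}$ for $1\le i\le T$. For $\beta\in\Z_{\ge0}^T$ put $|\beta|:=\sum_i\beta_i$ and $\pi(\beta):=\big(\sum_i\beta_ia_{i\nu}\big)_{\nu\in I}$. The exponent of $\vu^\beta$ is then $\sum_i\beta_i\vs_i+\sum_\nu\pi(\beta)_\nu\vv_\nu$.

\begin{lemma}\label{graded}
In a minimal vanishing sum of terms $c\,\xi^{\alpha+qe}\vu^\beta$ with $c\in\F^\times$, $0\le\alpha\le A^4$, $0\le e\le A^2$ and $|\beta|\le A^2$, all terms have the same $\pi(\beta)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{relations} to the $r=T+2$ monomials $u_1,\dots,u_T,\xi,\xi^q$, with $B=A^4$. As $A$ is large, $4dNBJ^3\le B^{3r+2}=R^*$. So if $\beta$ and $\beta'$ occur in the sum, then $\sum_i(\beta_i-\beta_i')\vn_i$ is $(2r,R^*)$-sparse. Also $\sum_i(\beta_i-\beta_i')\vs_i$ is $(Tw,A^2R)$-sparse. Their difference $\sum_\nu(\pi(\beta)-\pi(\beta'))_\nu\vv_\nu$ is therefore $(w^*,R^*)$-sparse. Its coefficients have absolute value at most $2A^2R\le R^*$, so they vanish by Lemma \ref{split} i).
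\end{proof}

Let $\cR(a,b)\subset K$ be the $\F$-span of the monomials $\xi^\alpha\vu^\beta$ with $0\le\alpha\le a$ and $|\beta|=b$. These monomials may well be linearly dependent. All we need is that $\xi^q$ behaves as an independent variable over them.

\begin{proposition}\label{direct}
Let $b\le A^2$ and $G_0,\dots,G_{A^2}\in\cR(A^4,b)$. If $\sum_e\xi^{qe}G_e=0$, then every $G_e$ is zero.
\end{proposition}

\begin{proof}
Write each $G_e$ as a combination of the $\xi^\alpha\vu^\beta$, and let $G_{e,\pi}$ be the sum of the terms with $\pi(\beta)=\pi$. By Lemma \ref{graded} we have $\sum_e\xi^{qe}G_{e,\pi}=0$ for each $\pi$.

Divide $G_{e,\pi}$ by $\vz^{\sum\pi_\nu\vv_\nu}$, which is a unit on $Y$. By (4.5.1), the result is a combination of monomials as in Lemma \ref{degree} with $L=q/A$. Let $Q_0\in Y$ lie above $x_0$. If $G_{e,\pi}\ne0$, its order of vanishing at $Q_0$ is thus between $0$ and $3dN^dq/A<q$. The function $\xi^{qe}$ vanishes to order exactly $qe$ at $Q_0$. Hence the nonzero terms of $\sum_e\xi^{qe}G_{e,\pi}$ vanish to distinct orders at $Q_0$. As the sum is zero, there are no such terms.
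\end{proof}

\section{The Inverse Theorem for Power Maps}\label{sec5}

\subsection{The auxiliary function}\label{sec5.1}

We continue with the notation of Section \ref{sec4.2}.

\begin{proposition}\label{stepanov}
Let $E'$ be a nonzero element of the $\F$-span of $u_1,\dots,u_T$. Then $E'$ has at most $3d(T+1)R^{d+1}q/A$ zeros $Q\in Y$ with $x(Q)\in\F_q$.
\end{proposition}

\begin{proof}
Put $\delta(b):=\dim\cR(2A^4,b)$. Multiplication by $E'$ embeds $\cR(2A^4,b-1)$ in $\cR(2A^4,b)$, so the quotient
\[
W_b:=\cR(2A^4,b)\big/E'\cR(2A^4,b-1)
\]
has dimension $\delta(b)-\delta(b-1)$. Counting monomials gives $\delta(A^2)/\delta(0)\le(A^2+1)^T$. Hence we can fix $b$ with $1\le b\le A^2$ and $\log\big(\delta(b)/\delta(b-1)\big)\le TA^{-2}\log(A^2+1)$. Put $\cR:=\cR(A^4,b)$. Since $\cR(2A^4,b)=\cR+\xi^{A^4}\cR$ and $1-1/y\le\log y$ for $y>0$, we obtain
\[
\dim W_b\le\frac{2T\log(A^2+1)}{A^2}\,\dim\cR.\tag{5.1.1}
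\]

For $G_0,\dots,G_{A^2}\in\cR$ and $0\le j<A^3$ define
\[
G:=\sum_e\xi^{qe}G_e,\qquad G^{[j]}:=f^j\sum_e(x-x_0^q)^eD^{(j)}G_e .
\]
By the Leibniz rule and Lemma \ref{hasse} i), the operator $f^jD^{(j)}$ maps $\cR$ into $\cR(A^4+dj,b)$. As $dA^3+A^2\le A^4$, it follows that $G^{[j]}\in\cR(2A^4,b)$. We require every $G^{[j]}$ to map to zero in $W_b$. By (5.1.1), this imposes at most $2TA\log(A^2+1)\dim\cR$ linear conditions on a space of dimension $(A^2+1)\dim\cR$. As $A$ is large, there is a solution in which the $G_e$ are not all zero. For this solution $G\ne0$ by Proposition \ref{direct}.

Let $Q$ be a zero of $E'$ with $x(Q)\in\F_q$. Then $\xi^q(Q)=x(Q)-x_0^q$. For $j<A^3\le q$ the operator $D^{(j)}$ is $K^q$-linear, and therefore
\[
f(Q)^jD^{(j)}G(Q)=G^{[j]}(Q)=0 .
\]
So $G$ vanishes to order at least $A^3$ at $Q$. By (4.5.1), Lemma \ref{degree} applies to $G$ with $L=(T+1)RA^2q$. The number of such points $Q$ is thus at most $3dN^dL/A^3$, and $N\le R$.
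\end{proof}

\subsection{The zeros of a power sum}\label{sec5.2}

\begin{theorem}\label{zeros}
For all $d,T\ge1$ there is a constant $C=C(d,T)$ with the following property. Let $q$ be a prime power and let $C\le H\le q^{1/C}$. Then every power sum $E$ of type $(d,T)$ over $\F_q$, in any number $s$ of variables, has a reduction of order $g\le H^C$ and size at most $q/(g^dH)$ with at most $q^s/H$ sporadic zeros.

In particular, the zero set of $E$ in $X$ is the union of some classes of order $g$ and a set of at most $q^s/H$ points.
\end{theorem}

The examples $x^{(q-1)/g}-1$ and $x^{\sqrt q}-x$ (for square $q$) show that both parts of the zero set occur.

\begin{proof}
It is enough to treat integers $H$ satisfying HYP \ref{hyp}, and to bound the number of sporadic zeros by $5d^2q^s/H$. Indeed, we may then replace $H$ by $5d^2\lceil H\rceil$ and enlarge $C$.

\medskip
{\bf Step 1}. \emph{Construction of the reduction.}
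Apply Lemma \ref{split} to the exponents of $E$, and write $Np^l\vm_i=\vn_i+(q-1)\vl_i$ with $\vl_i\in\Z^\rho$. Put $g:=\gcd(N,q-1)$, so that $g\le R\le H^{C_1}$. We place $i$ and $i'$ in the same block if $a_{i\nu}=a_{i'\nu}$ for all $\nu$ and $\vs_i\equiv\vs_{i'}\pmod N$. Choose $i(\cB)\in\cB$ arbitrarily, and for $i\in\cB$ put
\[
\vt_i:=(\vs_i-\vs_{i(\cB)})/N=(\vn_i-\vn_{i(\cB)})/N .
\]
Then $N\big(p^l(\vm_i-\vm_{i(\cB)})-\vt_i\big)=(q-1)(\vl_i-\vl_{i(\cB)})$. The integers $N/g$ and $(q-1)/g$ are coprime. Hence $\vl_i-\vl_{i(\cB)}=(N/g)\vk_i$ with $\vk_i\in\Z^\rho$, and (3.2.1) holds. The size is at most $2q/A^5\le q/(g^dH)$. This reduction does not depend on the polynomials $f_j$ or on $s$.

\medskip
{\bf Step 2}. \emph{For $s=1$ there are at most $q/H$ sporadic zeros.}
Let $\zeta\in\mu_g^\rho$, and choose $\omega\in\mu_N^\rho$ with $\omega_j^{N/g}=\zeta_j$ for all $j$. Let $(x,\vz)\in Y$ with $x\in X_\zeta$. Then $z_j^{q-1}$ is an $N$-th root of unity whose $(N/g)$-th power is $\zeta_j$. Multiplying $z_j$ by a suitable element of $\mu_N$ multiplies $z_j^{q-1}$ by any given element of $\mu_{N/g}$. So above every $x\in X_\zeta$ there is a point $Q\in Y$ with $z_j^{q-1}=\omega_j$ for all $j$. At this point $E(x)^{p^l}=E'(Q)$, where
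\[
E':=\sum_ic_i^{p^l}\omega^{\vl_i}u_i=\sum_{\cB}\omega^{\vl_{i(\cB)}}u_{i(\cB)}E_{\cB,\zeta}\ \in K .
\]

Suppose that $E'=0$, and partition the first sum into minimal vanishing subsums. In each of them the row $(a_{i\nu})_\nu$ is constant by Lemma \ref{graded}. The class of $\vn_i$ modulo $N$ is also constant, by the linear independence noted in Section \ref{sec2}. So each minimal subsum lies within a block, and $\zeta$ is degenerate.

Thus Proposition \ref{stepanov} applies to every nondegenerate $\zeta$. There are at most $R^d$ of these, so the number of sporadic zeros is at most $3d(T+1)R^{2d+1}q/A\le q/H$.

\medskip
{\bf Step 3}. \emph{Restriction to lines.}
Let $s$ be arbitrary, let $a$ and $b$ be $s$-tuples of indeterminates, and let $y$ be one more indeterminate. The automorphism $a\mapsto a-yb$ of $\F_q[a,b,y]$ carries $f(a+yb)$ and its derivative in $y$ to $f(a)$ and $\sum_ib_i\partial_if(a)$. These are coprime, because $f$ is squarefree and $\F_q$ is perfect. Hence $f(a+yb)$ is a separable polynomial in $y$ over $\F_q(a,b)$. The product of its discriminant and its leading coefficient is a nonzero polynomial $\Omega(a,b)$ of degree at most $2d^2$.

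Let $\sigma$ be the size of the reduction. For each nondegenerate $\zeta$ choose a block with $E_{\cB,\zeta}\ne0$. Then $\Omega_\zeta:=f^\sigma E_{\cB,\zeta}$ is a nonzero polynomial of degree at most $2d\sigma$. Call a pair $(a,b)\in\F_q^s\times\F_q^s$ \emph{good} if $\Omega(a,b)\ne0$ and $\Omega_\zeta(a)\ne0$ for all nondegenerate $\zeta$. By the Schwartz--Zippel lemma, the proportion of pairs that are not good is at most $(2d^2+2d\sigma g^d)/q\le4d^2/H$.

For a good pair the polynomials $f_j(a+yb)\in\F_q[y]$ are nonconstant and their product is squarefree. So $E(a+yb)$ is a power sum of type $(d,T)$ in one variable, with the same exponents and the same reduction. Every $\zeta$ that is nondegenerate for $E$ remains so for $E(a+yb)$, since $\Omega_\zeta(a+yb)$ is nonzero at $y=0$. By Step 2, the point $a+yb$ is a sporadic zero of $E$ for at most $q/H$ values $y\in\F_q$. If $a$, $b$ and $y$ are chosen uniformly at random, then $a+yb$ is uniformly distributed in $\F_q^s$. The proportion of sporadic zeros is therefore at most $(4d^2+1)/H$.
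\end{proof}

\subsection{The Gowers norms}\label{sec5.3}

The $k$-th difference of a power sum is again a power sum. This leads to the following inverse theorem.

\begin{theorem}\label{inverse}
For all $d,T,k\ge1$ there is a constant $C=C(d,T,k)$ with the following property. Let $C\le H\le q^{1/C}$. Let $F\colon\F_q^s\to\F_q$ be a map that agrees on $X$ with a power sum $\sum_ic_i\vf^{\vm_i}$ of type $(d,T)$, and suppose that $\theta_k(F)\ge1/H$. Then there is a class of order $g\le H^C$, with at least $q^s/H^C$ elements, on which $F$ agrees with a map of algebraic degree less than $k$.

If $T=1$, then moreover $p^l\vm_1\equiv\vt\pmod{(q-1)/g}$ for some $l\ge0$ and some $\vt\in\Z^\rho$ such that $\vf^{\vt}$ is a polynomial and $\Delta^k\vf^{\vt}$ is the zero polynomial.
\end{theorem}

\begin{proof}
{\bf Step 1}. \emph{Finding a large degenerate class.}
For distinct subsets $S,S'$ of $[k]:=\{1,\dots,k\}$, the $2s$ coordinates of $x+h_S$ and $x+h_{S'}$ are independent linear forms. So $\prod_Sf(x+h_S)$ is squarefree, and
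\[
E:=\sum_{i,S}(-1)^{k-|S|}c_i\,\vf(x+h_S)^{\vm_i}
\]
is a power sum of type $(2^kd,2^kT)$. Its terms are indexed by the pairs $(i,S)$, and its exponent vectors have one component in $\Z^\rho$ for each subset of $[k]$. It agrees with $\Delta^kF$ on its domain, whose complement has density at most $2^kd/q\le1/(4H)$.

Apply Theorem \ref{zeros} to $E$, with $4H$ in place of $H$. The degenerate classes have total density at least $1/(2H)$. So one of them, indexed by $\zeta=(\zeta_S)_S$ say, has density at least $1/(2Hg^{2^kd})\ge H^{-C}$. The linear surjection $(x,h)\mapsto x+h_{[k]}$ maps it into $X_{\zeta_{[k]}}$. This class therefore has at least $q^s/H^C$ elements.

\medskip
{\bf Step 2}. \emph{The block sums give a functional equation.}
The size of the reduction is less than $(q-1)/(2g)$. Two integers that are smaller than this in absolute value and congruent modulo $(q-1)/g$ are equal. Let $\cB$ be a block with chosen index $(i_0,S_0)$. By (3.2.1), for $(i,S)\in\cB$ the components of $\vt_{i,S}$ and $\vk_{i,S}$ away from $S$ and $S_0$ vanish.

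Suppose first that $S=S_0$ for all $(i,S)\in\cB$. Then $E_{\cB,\zeta}$ involves only $x+h_{S_0}$ and $\zeta_{S_0}$. Its vanishing shows that $\sum_{(i,S_0)\in\cB}c_i\vf^{\vm_i}$ is zero on $X_{\zeta_{S_0}}$.

Otherwise call $\cB$ \emph{mixed}. For $(i,S)\in\cB$ with $S\ne S_0$, the $S_0$-component of $\vt_{i,S}$ is congruent to $-p^l\vm_{i_0}$. So it is a vector $-\vt_0$ that depends only on $\cB$. Add $\vt_0$ to the $S_0$-component of every $\vt_{i,S}$ with $(i,S)\in\cB$, including those with $S=S_0$. The result is concentrated in the component $S$, where it has a value $\vt'_{i,S}$ with
\[
p^l\vm_i=\vt'_{i,S}+\frac{q-1}g\,\vk'_{i,S},\qquad\vk'_{i,S}\in\Z^\rho .
\]
Put $c_{i,S}:=c_i^{p^l}\zeta_S^{\vk'_{i,S}}$. Then $(c_i\vf^{\vm_i})^{p^l}=c_{i,S}\vf^{\vt'_{i,S}}$ on $X_{\zeta_S}$. Multiplying $E_{\cB,\zeta}=0$ by $\zeta_{S_0}^{\vk'_{i_0,S_0}}\vf(x+h_{S_0})^{\vt_0}$ gives
\[
\sum_{(i,S)\in\cB}(-1)^{k-|S|}c_{i,S}\,\vf(x+h_S)^{\vt'_{i,S}}=0 .
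\]

Let $\Phi_S$ be the rational function $\sum c_{i,S}\vf^{\vt'_{i,S}}$, where the sum is over those $i$ for which $(i,S)$ lies in a mixed block. We have shown that $F^{p^l}=\Phi_S$ on $X_{\zeta_S}$, and that
\[
\sum_S(-1)^{k-|S|}\Phi_S(x+h_S)=0\tag{5.3.1}
\]
as an identity of rational functions.

\medskip
{\bf Step 3}. \emph{Solving the functional equation.}
For each $j$ apply to (5.3.1) the difference operator attached to the shift $h_j\mapsto h_j+h_j'$, with new indeterminates $h_j'$. Only the term with $S=[k]$ survives, so $\Phi:=\Phi_{[k]}$ satisfies $\Delta^k\Phi=0$. The denominator of $\Phi(x)$ divides a power of $f(x)$. The identity $\Delta^k\Phi=0$ expresses $\Phi(x)$ through the $\Phi(x+h_S)$ with $S\ne\emptyset$, whose denominators are prime to $f(x)$. Hence $\Phi$ is a polynomial. On $X_{\zeta_{[k]}}$ the map $F$ is the composite of $\Phi$ and an automorphism of $\F_q$, and this composite has algebraic degree less than $k$.

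If $T=1$, a block that is not mixed has a single term, so its block sum cannot vanish. Thus all blocks are mixed, and $\Phi$ is a nonzero multiple of $\vf^{\vt}$ with $\vt=\vt'_{1,[k]}$.
\end{proof}

We can now prove the main result. Recall the index $\gamma_k(m)$ from Section \ref{sec1.4}.

\begin{theorem}\label{main}
For every $k\ge2$ there is a constant $C=C(k)$ such that the following holds for every finite field $\F_q$ and every nontrivial additive character $\psi$.
\begin{enumerate}
\item[i)] For every $m\ge1$,
\[
(2\gamma_k(m))^{-2^k}\le\theta_k(x^m)\le C\gamma_k(m)^{-1/C}.
\]
\item[ii)] For every $m\ge1$ prime to $q-1$,
\[
(3\gamma_k(m))^{-1}\le\|\psi(x^m)\|_{U^k}\le C\gamma_k(m)^{-1/C}.
\]
\item[iii)] If $F=\sum_{i=1}^Ta_ix^{m_i}$ with $a_i\in\F_q^\times$ and $m_i\ge1$, then
\[
\|\psi(F)\|_{U^k}^{2^k}\le C\gamma_k(m_1)^{-1/C}+\max_{b\in\F_q^T,\ b_1\ne0}\frac1{q-1}\Big|\sum_{y\in\F_q^\times}\psi\Big(\sum_ib_iy^{m_i}\Big)\Big| .
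\]
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\gamma:=\gamma_k(m)$ and $\theta:=\theta_k(x^m)$.

\medskip
{\bf Step 1}. \emph{The upper bound in} i).
Let $C_0$ be the constant of Theorem \ref{inverse} for $d=T=1$, and put $H:=(\gamma/2)^{1/C_0}$. Then $H\le q^{1/C_0}$. Suppose that $H\ge C_0$ and $\theta\ge1/H$. Theorem \ref{inverse}, applied with $f=x$, and Lemma \ref{weight} give $g\le\gamma/2$ and $t\ge0$ with $\wt(t)<k$ and $p^lm\equiv t\pmod{(q-1)/g}$. Choose $l'\ge0$ with $n\mid l+l'$. Then $(q-1)/g$ divides $m-p^{l'}t$, and $\wt(p^{l'}t)<k$. So $\gamma\le g$, a contradiction. Hence $H<C_0$ or $\theta<1/H$, and in both cases $\theta\le C_0/H$.

\medskip
{\bf Step 2}. \emph{The lower bound in} i).
Let $t$ attain the minimum in the definition of $\gamma$. The group $U:=\{x\in\F_q^\times\mid x^m=x^t\}$ has $(q-1)/\gamma\ge q/(2\gamma)$ elements. By Lemma \ref{weight}, $\Delta^kx^m$ vanishes whenever all the points $x+h_S$ lie in $U$. By the monotonicity of the Gowers norms, the proportion of such $(x,h)$ is
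\[
\|1_U\|_{U^k}^{2^k}\ge\|1_U\|_{U^1}^{2^k}\ge(2\gamma)^{-2^k}.
\]

{\bf Step 3}. \emph{Passing to the norms.}
Let $F$ be as in iii). Substitute $(x,h)\mapsto(yx,yh)$ and average over $y\in\F_q^\times$. As $\Delta^kx^{m_i}$ is homogeneous of degree $m_i$, we get
\[
\|\psi(F)\|_{U^k}^{2^k}=\Ex_{x,h}\ \Ex_{y\in\F_q^\times}\ \psi\Big(\sum_ia_i\,\Delta^kx^{m_i}(x,h)\,y^{m_i}\Big).\tag{5.4.1}
\]
Bounding the inner mean by $1$ where $\Delta^kx^{m_1}$ vanishes, we obtain iii) from i).

Finally let $F=x^m$ with $m$ prime to $q-1$, and let $\nu$ denote the left hand side of (5.4.1). The inner mean is $1$ where $\Delta^kx^m$ vanishes and $-1/(q-1)$ elsewhere. So $\theta=\nu+(1-\nu)/q$. Moreover $\nu$ is the mean over $h_1$ of the nonnegative numbers $\|\psi(F(x+h_1)-F(x))\|_{U^{k-1}}^{2^{k-1}}$, and the term $h_1=0$ shows that $\nu\ge1/q$. Hence $\theta/2\le\nu\le\theta$, and ii) follows from i) after enlarging $C$.
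\end{proof}

\begin{corollary}\label{corprime}
For all $T\ge1$, $k\ge2$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for all sufficiently large primes $p$. Suppose that the exponents $1\le m_1,\dots,m_T<p-1$ satisfy {\rm(1.2.1)}, and that $\gcd(m_1-t,p-1)<p^{1-\varepsilon}$ for $0\le t<k$. Then
\[
\|\psi(a_1x^{m_1}+\dots+a_Tx^{m_T})\|_{U^k}\le p^{-\delta}\quad\text{for all }a_1,\dots,a_T\in\F_p^\times .
\]
\end{corollary}

\begin{proof}
Since $t\equiv\wt(t)\pmod{p-1}$, we have $\gamma_k(m_1)\ge p^\varepsilon/2$. Now combine Theorem \ref{main} iii) with Bourgain's estimate (1.2.2).
\end{proof}

\begin{corollary}\label{corbinary}
Let $q=2^n$ with $n\ge2$, and let $\ell$ be the least prime factor of $q-1$. Let $1\le m<q-1$ be prime to $q-1$, with $\wt(m)\ge k\ge2$. Then $\Tr(x^m)$ differs from every Boolean function of degree less than $k$ in at least $2^{n-1}(1-C\ell^{-1/C})$ points, where $C=C(k)$. In particular, this distance is $(1-o(1))2^{n-1}$ uniformly in $m$ when $k$ is fixed and $n\to\infty$ through the primes.
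\end{corollary}

\begin{proof}
Reducing an integer by means of the relation $2^n\equiv1\pmod{q-1}$ does not increase its weight. So $m$ is not congruent modulo $q-1$ to any $t\ge0$ with $\wt(t)<k$. Thus $\gamma_k(m)$ is a divisor of $q-1$ greater than $1$, and $\gamma_k(m)\ge\ell$. The $U^k$-norm bounds the correlation with every Boolean function of degree less than $k$, so the first claim follows from Theorem \ref{main} ii). If $n$ is prime, then $2$ has order $n$ modulo $\ell$, and so $\ell>n$.
\end{proof}

\end{document}
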